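\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[top=3cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=red, citecolor=blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\MB}{{\mathbf M}_{\mathrm B}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\fib}{\mathrm{fib}}
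\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sX}{{\mathsf X}}

\begin{document}
\title{Jump loci of absolute Hodge classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, on a smooth projective variety, the torsion local systems of rank one whose cohomology contains at least $k$ independent absolute Hodge classes of a given codimension are the torsion points of a finite union of torsion-translated subtori. The main step concerns an arbitrary morphism to an abelian variety: outside finitely many proper torsion-translated subtori, all these classes are supported on fibers. We give a version for singular projective varieties with $H^1$ pure of weight one. Lastly, for every curve of genus at least three, we deduce the Hodge conjecture for all powers of almost all Prym varieties of its cyclic \'etale covers.
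\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety and let $\MB(X,1)$ be the algebraic group of rank one local systems on $X$. By theorems of Green--Lazarsfeld, Arapura and Simpson (\cite{GL}, \cite{Ar}, \cite{S93}), the cohomology jump loci
$$\Sigma^i_k=\{L\in \MB(X,1):\ \dim_\C H^i(X,L)\ge k\}$$
are finite unions of \emph{torsion cosets}. By this we mean translates, by torsion points, of subtori whose tangent space is a sub-Hodge structure of $H^1(X,\Q)$. The theory of absolute sets of Budur and Wang \cite{BW} extends this to a large class of functorial invariants. Esnault--Kerz \cite{EK} and Lerer \cite{Le} treat singular varieties with $W_0H^1(X,\Q)=0$. Jump loci of Hodge numbers are studied in \cite{S93}, \cite{Bu} and \cite[Section 5]{Le}.

These invariants are ranks of matrices which depend algebraically on $L$, on the Betti side or on the de Rham side. In this paper we consider an invariant for which no such description is available. If $L$ is torsion, then $H^{2i}(X,L)$ is an eigenspace in the cohomology of a finite abelian cover $X'$ of $X$. We let
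$$\AH^i(X,L)\subset H^{2i}(X,L)$$
be its intersection with the complex span of the absolute Hodge classes of $X'$, in the sense of Deligne \cite{DMOS}. It contains the components of all algebraic cycles of codimension $i$ on $X'$, and it is spanned by them if the Hodge conjecture holds. Its dimension is defined only at torsion points, and it is not determined by Hodge numbers. We prove that it nevertheless obeys the same structure theorem as the Betti numbers:

\begin{thm}[\ref{thm_smooth}]\label{intro1}
Let $X$ be a smooth complex projective variety and $i,k\ge 0$. Then
$$\{L\in\MB(X,1)\ \text{torsion}:\ \dim_\C \AH^i(X,L)\ge k\}$$
is the set of torsion points of a finite union of torsion cosets.
\end{thm}

In particular, the dimension of the space of absolute Hodge classes on the cover of $X$ with group $H_1(X,\Z/N)$ is polynomial periodic in $N$ (Corollary \ref{cor_periodic}).

Call a set of local systems \emph{thin} if it lies in a finite union of torsion cosets of positive codimension. Theorem \ref{intro1} follows from a generic vanishing theorem for cycles. It makes no assumption on the morphism, on the abelian variety, or on the order of the local system.

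\begin{thm}[\ref{thm_main}]\label{intro2}
Let $f:X\to A$ be a morphism from a smooth complex projective variety to an abelian variety. For all torsion $L\in\MB(A,1)$ outside a thin set, every element of $\AH^i(X,f^*L)$ is a sum of classes supported on fibers of $f$.
\end{thm}

For example, suppose that $f$ is finite, $\dim X>0$ and $A$ is simple. Then there is a single cover in the tower $X\times_{A,[N]}A$, $N\ge 1$, from which all the algebraic cycles of the tower are pulled back, up to homological equivalence with rational coefficients.

For a singular projective variety the graded pieces of the weight filtration are motives for absolute Hodge classes. Under the weight condition of \cite{EK} and \cite{Le} we obtain:

\begin{thm}[\ref{thm_sing}]\label{intro3}
Let $X$ be a complex projective variety with $W_0H^1(X,\Q)=0$ and let $i,j,k\ge0$. The torsion local systems $L$ such that $\Gr^W_{2i}H^j(X,L)$ contains $k$ independent absolute Hodge classes are the torsion points of a finite Boolean combination of torsion cosets.
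\end{thm}

Applied to the powers of $X$, Theorem \ref{intro2} bounds the motivic Galois group of $H^\bullet(X,L)$ from below. We carry this out for a curve $C$. If $L$ has order $N>1$, let $P_L$ be the abelian subvariety of the Jacobian of the corresponding cyclic cover with $H^1(P_L,\C)=\bigoplus_{a\in(\Z/N)^\times}H^1(C,L^a)$.

\begin{thm}[\ref{thm_prym}]\label{intro4}
Let $C$ be any smooth complex projective curve of genus at least $3$. For all torsion $L\in \MB(C,1)$ outside a thin set, the Hodge conjecture holds for all powers of $P_L$.
\end{thm}

The closest earlier work that we know concerns divisors. Silverman \cite{Si} and Ellenberg \cite{El} studied Mordell--Weil ranks in towers of covers of a curve, and finite generation of Mordell--Weil groups in unramified abelian towers is proved in the recent preprint \cite{MW}. The algebraic cycles needed in Theorem \ref{intro4} are due to Schoen \cite{Sc} (see also \cite{PZ}); our contribution is that, together with divisors, they generate all Hodge classes. Our method uses the Galois action, so it does not reach Hodge classes which are not known to be absolute.

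We now describe the proof of Theorem \ref{intro2}. Modulo a prime $p$ of good reduction, twisted de Rham cohomology forms a coherent sheaf on the dual abelian variety. An absolute Hodge class gives a vector that stays in the Hodge filtration under all iterates of the divided Frobenius. If this happens on a Zariski dense set, we get a subsheaf of the Hodge filtration which is too positive to exist. The use of Frobenius in the study of jump loci goes back to Pink and Roessler \cite{PR}, and the interplay of Verschiebung with the Fourier--Mukai transform is borrowed from Hacon and Patakfalvi \cite{HP} (see also \cite{Ba}).

Two difficulties remain. First, the required negativity of the Hodge filtration is false in general, because $Rf_*\C$ may involve constant Hodge structures as tensor factors. We remove these by pairing classes which belong to two different local systems (Section \ref{sec_van}). Second, the order of $L$ may be divisible by all small primes. We therefore run the argument on all torsion cosets at once, with polynomial bounds for the number of bad primes (Section \ref{sec_int}) and for the degree of the exceptional locus (Section \ref{sec_frob}). We conclude by a descent on the order of $L$ (Section \ref{sec_main}). Section \ref{sec_loci} contains the applications.

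\medskip
\paragraph{\bf{Notation}} If $A$ is an abelian variety with dual $B$ and $y\in B$, then $L_y$ is the unitary local system with underlying line bundle $y$. Torsion cosets in $\MB(A,1)$ correspond to torsion translates of abelian subvarieties of $B$. A unitary local system and its line bundle with connection are denoted by the same symbol. We omit Tate twists and pullbacks when no confusion can arise.

\section{Fibral and vanishing cohomology}\label{sec_van}

\subsection{The decomposition}\label{sec_dec}
Let $G$ be the complex Tannaka group of the category of motives for absolute Hodge classes over $\C$ \cite[II, \S6]{DMOS}. It is pro-reductive and it acts on $H^k(X,L)(j)$, for $X$ smooth projective and $L$ torsion. Cup products, pullbacks and Gysin maps are equivariant, and $\AH^i(X,L)=H^{2i}(X,L)(i)^G$. We call all elements of this space absolute Hodge classes.

Let $S$ be a semisimple perverse sheaf of geometric origin on an abelian variety $A$ with dual $B$. The sets $\{y\in B:\dim H^k(A,S\otimes L_y)\ge r\}$ are finite unions of torsion cosets, and they are different from $B$ if $k\ne0$ and $r>0$ (\cite{KW}, \cite{Sch}). One calls $S$ \emph{negligible} if its Euler characteristic is zero. We will need the following refinement, which is also found in \cite{Sch}.

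\begin{lem}\label{lem_codim}
Let $S$ be simple and not negligible, and $k\neq 0$. Then $\{y:H^k(A,S\otimes L_y)\ne0\}$ has codimension greater than $|k|$ in $B$.
\end{lem}
\begin{proof}
After twisting $S$, a component is the dual of a quotient $q:A\to A'$ with connected fibers of dimension $c>0$. Generic vanishing on $A'$ gives ${}^p\cH^k(Rq_*S)\neq0$. Hence $|k|\le c$. If equality holds then $S$ is a shifted pullback from $A'$ by \cite[4.2.6.2]{BBD}, so it is negligible.
\end{proof}

In the rest of this section $X$ is smooth projective of dimension $n$, $g:X\to A$ is a morphism, $L_0$ is a torsion local system of rank one on $X$, and $i$ is fixed. Put $L(y)=L_0\otimes g^*L_y$. By the decomposition theorem $Rg_*L_0\cong\bigoplus_k S^k[-k]$ with $S^k$ semisimple perverse. Write
$$S^{2i}=P\oplus M\oplus(\text{negligible}),$$
where $P$ has finite support and each simple summand of $M$ is non-negligible with support of positive dimension.

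\begin{defi}
A point $y\in B$ is \emph{regular} if all the numbers $\dim H^k(X,L(y))$ are minimal as functions of $y$. We let $H_{\fib}(y)\subset H^{2i}(X,L(y))$ be the span of the classes supported on fibers of $g$, and $H_{\van}(y)\subset H^{2i}(X,L(y))$ the space of classes which restrict to zero on every fiber.
\end{defi}

The points which are not regular form a thin set.

\begin{lem}\label{lem_fib}
(1) If $y$ is regular, then $H^{2i}(X,L(y))$ is the direct sum of $H_{\fib}(y)=H^0(A,P\otimes L_y)$ and $H_{\van}(y)=H^0(A,M\otimes L_y)$.

(2) There is an integer $a(g,L_0)$ such that $\dim \AH^i(X,L(y))\ge a(g,L_0)$ for all torsion $y$. For regular $y$, equality holds if and only if $H_{\van}(y)^G=0$, and then $\AH^i(X,L(y))\subset H_{\fib}(y)$.
\end{lem}
\begin{proof}
(1) By semicontinuity, the cohomology of each summand of $Rg_*L_0$ has its generic dimension at a regular $y$. So only $P$ and $M$ contribute in degree $2i$. A simple perverse sheaf with support of positive dimension has stalks in negative degrees and costalks in positive degrees. This gives the two equalities.

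(2) Let $\Gamma\subset A$ be a finite set containing the support of $P$. Put $Z=g^{-1}(\Gamma)$, let $\widetilde Z$ be a resolution of $Z$, and trivialize $L_y$ near $\Gamma$. By the same remark on stalks, the composition
$$H^{2i}_Z(X,L(y))\to H^{2i}(X,L(y))\to H^{2i}(Z,L(y))=H^{2i}(Z,L_0)$$
has image $P_\Gamma:=\bigoplus_{c\in\Gamma}P_c$, for every $y$. By \cite[8.2.7, 8.2.8]{D74}, the image of the first map is that of the Gysin map from $\widetilde Z$, and the kernel of the second is that of the pullback to $\widetilde Z$. So $P_\Gamma$ is a $G$-submodule of $H^{2i}(\widetilde Z,L_0)$ which does not depend on $y$, and it is a subquotient of $H^{2i}(X,L(y))$. For regular $y$ the decomposition in (1) is $G$-stable and $H_{\fib}(y)\cong P_\Gamma$. Since $G$ is reductive, we can take $a(g,L_0)=\dim P_\Gamma^G$.
\end{proof}

\subsection{Pairs of local systems}
Let $E=\End(M)$ and write $M=\bigoplus_\alpha U_\alpha\otimes M_\alpha$, with the $M_\alpha$ simple and distinct. Then $E=\prod\End(U_\alpha)$ acts faithfully on $H_{\van}(y)$ for regular $y$. By Poincar\'e duality $H_{\van}(y)^\vee$ is the vanishing part of $H^{2n-2i}(X,L(y)^{-1})$. For regular $y_1,y_2$ we thus have a subspace
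$$H'(y_1,y_2):=\Hom_E(H_{\van}(y_2),H_{\van}(y_1))\subset H^{2n}(X\times X,L(y_1)\boxtimes L(y_2)^{-1}).$$
Fix a bound $d$ for the total Betti number of all rank one local systems on $X$.

\begin{lem}\label{lem_pair}
Let $y_0,\dots,y_d$ be regular torsion points with $H_{\van}(y_a)^G\ne0$ for all $a$. Then $H'(y_a,y_b)$ contains a nonzero absolute Hodge class for some $a\neq b$.
\end{lem}
\begin{proof}
Let $g':X'\to A$ be the composition of $g$ with the cyclic cover defined by $L_0$, and let $R$ be a resolution of $X'\times_AX'$. One has $\End(Rg'_*\Q)=H_{2n}(X'\times_AX')(-n)$, see \cite{CH}. This mixed Hodge structure maps onto $\End({}^p\cH^{2i}Rg'_*\Q)$, which is pure of weight $0$, and its part of weight at most $0$ is the image of $H_{2n}(R)(-n)$. Hence there is a surjection $H_{2n}(R,\C)(-n)\to E$, and for each regular torsion $y$ the action of $E$ on $H_{\van}(y)$ is induced by pullback to $R$, cap product and pushforward. It follows that $G$ acts on $E$ by algebra automorphisms, compatibly with all the modules $H_{\van}(y)$.

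Let $(e_j),(e^j)$ be dual bases of $E$ for the trace form. The operator $u\mapsto\sum e_jue^j$ is then a $G$-equivariant projector of $\Hom(H_{\van}(y_b),H_{\van}(y_a))$ onto $H'(y_a,y_b)$. It is the normalized partial trace over the spaces $U_\alpha$.

Choose invariants $v_a\in H_{\van}(y_a)$ and $w_a\in H_{\van}(y_a)^\vee$ with $w_a(v_a)\ne0$. Put $U=\bigoplus U_\alpha$ and $N_a=\bigoplus H^0(A,M_\alpha\otimes L_{y_a})$, and regard $v_a$ as a map $N_a^\vee\to U$ and $w_a$ as a map $U\to N_a^\vee$. The projection of $v_a\otimes w_b$ is zero if and only if $w_b\circ v_a=0$. Since $w_a\circ v_a$ has nonzero trace, there is $u_a$ in the image of $v_a$ with $w_a(u_a)\neq0$. If $w_b\circ v_a=0$ for all $a\ne b$, then $u_0,\dots,u_d$ are linearly independent. But $\dim U\le d$.
\end{proof}

\subsection{Filtered $\cD$-modules}\label{sec_D}
On a smooth scheme over a ring we let $\cD$ be the enveloping algebra of the tangent sheaf $\Theta$, without divided powers. We use right modules with decreasing filtrations, so that $F^aM\cdot\Theta\subset F^{a-1}M$. A filtered complex means a complex of graded modules over the Rees algebra of $\cD$. We put $\DR(M)=M\otimes^L_{\cD}\cO$, with
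$$F^a\DR(M)=[\,\cdots\to F^{a+1}M\otimes\Theta\to F^aM\,]$$
ending in degree $0$, and we write $\DD$ for the duality functor. For a filtered complex $\cN$ we put $\cN^{\ge a}=F^a\DR(\cN)\otimes\cD$. If $\cN$ is a complex of induced modules $\cE\otimes\cD$ with shifted order filtrations, this is the subcomplex of the terms whose generators $\cE$ lie in $F^a$.

Let
$$\cM(L_0)=Rg_*(\Omega^\bullet_X\otimes L_0\otimes g^*\cD_A),$$
so that $\DR(\cM(L_0)\otimes L_y)=Rg_*(\Omega_X^\bullet\otimes L(y))$ with its Hodge filtration. Over $\C$, Saito's theorems \cite{Sa}, applied to $X'$, show that $\cM(L_0)$ is strict, satisfies relative hard Lefschetz, and is the sum of its shifted cohomology modules. These correspond to the $S^k$, and we keep the letters $P,M,M_\alpha$ for filtered modules. The decomposition $M=\bigoplus U_\alpha\otimes M_\alpha$ respects filtrations, for suitable filtrations on $U_\alpha$ and $M_\alpha$ \cite[1.13]{D87}. Poincar\'e duality identifies $M^*:=\DD(M)(-n)$ with the analogous summand of $\cH^{2n-2i}\cM(L_0^{-1})$.

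Let $M'\subset M\boxtimes M^*$ be the image of the projector used in Lemma \ref{lem_pair}. On $A\times A$ we obtain a decomposition of filtered complexes
\begin{equation}\label{eq_dec}
\cN:=\big(\cM(L_0)\boxtimes\cM(L_0^{-1})\big)[2n]\ \cong\ M'\oplus M''\oplus\cN',
\end{equation}
where $M'\oplus M''$ is the non-negligible part of $\cH^0\cN$. For regular $y_1,y_2$, the contribution of $M'$ to $H^{2n}(X\times X,L(y_1)\boxtimes L(y_2)^{-1})$ is $H'(y_1,y_2)$. The reason for passing from $M$ to $M'$ is the following:

\begin{lem}\label{lem_neg}
The complex $\DD(M'^{\,\ge n})$ has cohomology only in negative degrees.
\end{lem}
\begin{proof}
Put $Q=\bigoplus_\alpha \DD(M_\alpha)\boxtimes M_\alpha$, so that $\DD(M')\cong Q(n)$. Resolving by induced modules, we see that $\DD(M'^{\,\ge n})$ is the cone of $Q^{\ge1}\to Q$. We must therefore show that $F^1Q$ generates $Q$. The summands of $Q$ are simple, so it is enough that each has $F^1\neq0$. On a smooth dense open subset of its support, of dimension $s\ge1$, we have $M_\alpha=\omega\otimes\mathcal V$ for a filtered flat bundle $\mathcal V$. Choose $b$ with $\Gr^b_F\mathcal V\ne0$. Then $F^{b+s}M_\alpha\ne0$ and $F^{-b}\DD(M_\alpha)\ne0$, so $F^s(\DD(M_\alpha)\boxtimes M_\alpha)\neq0$.
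\end{proof}

\section{Integral models}\label{sec_int}

We fix $f:X\to A$ and a second abelian variety $A'$ over a number field $K\subset\C$. Let $B,B'$ be the duals of $A,A'$, and assume that all homomorphisms between these four abelian varieties are defined over $K$. We also fix norms on the groups of homomorphisms, symmetric very ample line bundles, and smooth projective models over a localization of $\cO_K$. The letter $C$ denotes positive constants which depend only on these data, and which may change from line to line.

The variable data are a real number $Y\ge2$, a positive integer $m\le Y$, and a surjective homomorphism $q:A\to A'$ with $\|q\|\le Y$. Let $\iota:B'\to B$ be the dual of $q$. For $x_0\in B[m]$ we apply Section \ref{sec_van} to
$$g=q\circ f:X\to A',\qquad L_0=f^*L_{x_0},$$
so that $L(y)=f^*L_{x_0+\iota y}$ for $y\in B'$.

We consider only primes $p$ which split completely in $K$. For each of them we fix an embedding $\overline K\to\overline{\Q}_p$ and put $W=W(\overline{\F}_p)$. The words \emph{almost all $p$} mean all but at most $Y^C$ of these primes. The aim of this section is to prove:

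\begin{prop}\label{prop_int}
For almost all $p$, we have $p\nmid m$ and the following holds for every $x_0\in B[m]$. The filtered complex $\cN$ has a decomposition over $W$ whose generic fiber is of the form \eqref{eq_dec}, and the conclusion of Lemma \ref{lem_neg} holds modulo $p$.
\end{prop}

For a single pair $(q,m)$ this is a routine spreading out argument. The point is the polynomial bound on the number of exceptions.

\subsection{Controlled constructions}
Consider matrices over a polynomial ring, a Weyl algebra, or the Rees algebra of a Weyl algebra, over $K$ and in a fixed number of variables. We call such a matrix \emph{controlled} if its size, the degrees of its entries and the logarithmic heights of their coefficients are at most $Y^C$. A coherent sheaf on a product of our fixed models, or a morphism of such sheaves, is \emph{controlled} if it has a graded presentation by controlled matrices which is valid over $\Z_p$ for almost all $p$. Note that a nonzero element of $K$ of height at most $Y^C$ is a $p$-adic unit for almost all $p$.

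\begin{lem}\label{lem_control}
(1) The cokernel over $\Z_p$ of a controlled matrix has no $p$-torsion, for almost all $p$.

(2) Kernels, cokernels, tensor products, $\cH om$, higher direct images under projections and global sections of controlled sheaves and morphisms are controlled.

(3) The structure sheaves of the graphs of $q$ and $[m]$ are controlled.
\end{lem}
\begin{proof}
After homogenizing, all our rings are quadratic algebras of solvable type. In such an algebra with $r$ variables, a one-sided ideal generated in degrees at most $\delta$ has a Gr\"obner basis in degrees at most $2(\delta^2/2+\delta)^{2^{r-1}}$ \cite{AL}. A submodule of a free module of rank $l$ gives an ideal, if we replace the basis vectors by the monomials of degree $l-1$ in two new central variables. So the image of a controlled matrix has a Gr\"obner basis in degrees at most $Y^C$.

This basis is found by row reduction of matrices over $K$ of size and height at most $Y^C$. By Cramer's rule it is controlled, and so are the matrices expressing it and the given generators in terms of each other. For almost all $p$ these matrices are $p$-integral and the leading coefficients are units. The cokernel of the homogenized matrix is then free over $\Z_p$ on the standard monomials. This proves (1).

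Kernels and saturations are obtained from Gr\"obner bases by elimination. They are therefore controlled over $K$, and by (1) the resulting presentations are valid over $\Z_p$ for almost all $p$. Each operation in (2) is computed from free resolutions by a bounded number of such steps.

The graphs in (3) are smooth of degree at most $Y^C$, so they are cut out by forms of degree at most $Y^C$. Such a form vanishes on the graph as soon as it vanishes on its $r$-torsion points, for a suitable $r\le Y^{C}$. These points have bounded height, so the solutions of this linear system have a controlled basis. By (1) they define the flat closure of the graph for almost all $p$.
\end{proof}

\begin{lem}\label{lem_push}
Let $\cQ$ be a fixed bounded coherent filtered complex of $\cD$-modules on the model of $A$, and put $\cQ_{q,m}=(mq)_+[m]^*\cQ$. Fix an integer $a$. For almost all $p$, the cohomology modules over $\Z_p$ of $\cQ_{q,m}$ and of $\DD(\cQ_{q,m}^{\ge a})$ have no $p$-torsion. The coherent sheaves $\cH^k(F^a\cQ_{q,m})$ are controlled, together with the action of vector fields. The same holds on $A\times A$, with $q\times q$ in place of $q$.
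\end{lem}
\begin{proof}
Fix a left resolution of $\cQ$ by finite sums of induced modules $\cE\otimes\cD_A$, with $\cE$ an anti-ample line bundle. Only a bounded number of terms will matter. For almost all $p$ the map $mq$ is smooth, say of relative dimension $c$. Then $R(mq)_*[m]^*\cE$ is a vector bundle $\cE'$ in degree $c$, and $\cQ_{q,m}$ is represented by a complex of sums of induced modules $\cE'\otimes\cD_{A'}$.

Its differentials are direct images of fixed differential operators, that is, of $\cO$-linear maps on sheaves of principal parts of bounded order. By Lemma \ref{lem_control}(2) and (3), the $\cE'$ and the differentials are controlled. This proves the assertion on $\cH^k(F^a\cQ_{q,m})$. The complex $\DD(\cQ_{q,m}^{\ge a})$ is the transpose of a subcomplex, so it has the same form.

Cover $A'$ by fixed affine open sets, each embedded in an affine space. Direct image under a closed embedding is exact and contains the original module. It turns the cokernel of each differential into the cokernel of a controlled matrix. These cokernels contain the cohomology modules, and we conclude by Lemma \ref{lem_control}(1).
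\end{proof}

\subsection{Proof of Proposition \ref{prop_int}}
Let $\cQ=Rf_*(\Omega^\bullet_X\otimes f^*\cD_A)$. Then $\cM:=\cQ_{q,m}$ is the direct sum of the $\cM(f^*L_{x_0})$, $x_0\in B[m]$. Write $M^k=\cH^k\cM$. We repeatedly discard at most $Y^C$ primes.

Apply Lemma \ref{lem_push} to $\cQ$ and to $\Gr_F\cQ$. Since $\cM$ is strict over $K$, it is strict over $\Z_p$, and $\Gr_FM^k$ has no $p$-torsion. Apply it next to the cones of the powers of a fixed Lefschetz operator $\eta$ on $\cQ$. The cokernel of $\eta^k:M^{n-k}\to M^{n+k}(k)$, as a Rees module, has no $p$-torsion and vanishes over $\Q_p$. So $\eta^k$ is a filtered isomorphism. By Deligne's criterion \cite{D68}, $\cM\cong\bigoplus M^k[-k]$ over $\Z_p$.

We now bound the endomorphisms of $M^k$. The complex $\Gr^a_F\DR(M^k)$ is acyclic unless $0\le a\le n$. Hence $M^k$ is the cokernel of $F^1M^k\otimes\Theta\otimes\cD\to F^0M^k\otimes\cD$, and the filtrations on isomorphic simple summands of $M^k_\C$ differ by a shift of at most $n$. Therefore $\End(M^k_K)$ is the space of $\cO$-linear maps $F^{-n}M^k\to F^{-2n}M^k$ which commute with vector fields on $F^{1-n}M^k$. By Lemmas \ref{lem_control} and \ref{lem_push}, this semisimple algebra has a controlled basis and controlled structure constants.

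For almost all $p$ this basis spans an order which acts on $M^k_W$ and whose trace form is unimodular. Such an order is a product of matrix algebras over $W$. It is maximal, so it is all of $\End(M^k_W)$. Consequently, for each $x_0$, the punctual part, the negligible part and the remaining part of each $\cH^k\cM(L_0)$ are direct summands over $W$, and $E_W:=\End(M_W)$ is a product of matrix algebras. The same is true of $\End(M^*_W)$.

These two maximal orders are transposes of each other. Indeed, choose a regular torsion point $y$ of order prime to $p$. Modulo torsion, the lattices $H^0(\DR(M_W\otimes L_y))$ and $H^0(\DR(M^*_W\otimes L_{-y}))$ are dual to each other: the Poincar\'e pairing on $X_W$ is perfect, and fibral classes are orthogonal to vanishing classes. A maximal order which stabilizes a lattice in a faithful module is the full stabilizer, and the claim follows.

The projector onto $M'$ is $\sum_\alpha(\dim U_\alpha)^{-1}\sum_{j,l}e^\alpha_{jl}\otimes{}^te^\alpha_{lj}$ in terms of matrix units, so it is integral for $p>d$. All our projectors are filtered over $W[1/p]$. They are then filtered over $W$, because $\Gr_F$ has no $p$-torsion. This gives \eqref{eq_dec} over $W$.

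Lastly, apply Lemma \ref{lem_push} to $\cQ\boxtimes\cQ$ with $a=n$. The cohomology of the direct summand $\DD(M_W'^{\,\ge n})$ has no $p$-torsion, so it vanishes in degrees $\ge0$ by Lemma \ref{lem_neg}. This persists after derived reduction modulo $p$. \hfill$\qed$

\section{Frobenius and the Fourier--Mukai transform}\label{sec_frob}

We keep the notation of Section \ref{sec_int}. Let $\Sigma(x_0)$ be the set of regular torsion points $y\in B'$, of order prime to $p$, such that $H_{\van}(y)^G\neq0$. Torsion points of order prime to $p$ are identified with their reductions.

\begin{prop}\label{prop_frob}
For almost all $p\ge Y$ and every $x_0\in B[m]$, the reduction of $\Sigma(x_0)$ lies on a hypersurface of $B'_{\overline{\F}_p}$ of degree at most $p^C$.
\end{prop}

\subsection{Preliminaries}
We collect four facts, valid when $p$ is large in terms of the fixed data and prime to $m$.

\medskip
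\paragraph{\textbf{Hodge numbers.}} The loci $\{x\in B:h^b(X,\Omega^a_X\otimes L_x)\ge r\}$ are finite unions of torsion cosets \cite{S93}. For large $p$ these loci and their intersections on $B_W$ are the closures of the corresponding loci on the generic fiber, and the translations have order prime to $p$.

It follows that a torsion point of order prime to $p$ has the same Hodge numbers as its reduction. Hence, for $p\nmid N$, the Hodge cohomology of $X_N=X\times_{A,[N]}A$ is free over $\Z_p$ and its Hodge--de Rham spectral sequence degenerates.

Moreover, the inverse image of each of these cosets under $y\mapsto x_0+\iota y$ is empty or a translate of the kernel of a homomorphism of abelian schemes. It is flat over $W$ by \cite[7.5, Theorem 4]{BLR}. So \emph{every point of the special fiber of $B'$ is the specialization of a point of the generic fiber with the same Hodge numbers}.

\medskip
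\paragraph{\textbf{Divided Frobenius.}} Let $\sX$ be smooth projective over $\Z_p$, with $p>n+1$, and let $\Fr$ be the Frobenius of its special fiber. The crystalline Frobenius $\varphi$ gives a map $\varphi_n=p^{-n}\varphi:\mathbb H^\bullet(\sX,\Omega^{\ge n})\to H^\bullet_{\dR}(\sX)$. There is a morphism
$$\gamma:\Omega^n[-n]\to \Fr_*\Omega^\bullet$$
in the derived category of $\cO$-modules on the special fiber with the following property. On every finite \'etale cover of $\sX$, the reduction of $\varphi_n$ is induced by the projection $\Omega^{\ge n}\to\Omega^n[-n]$ followed by $\gamma$. See \cite{FM}, \cite{Ka}, \cite{DI}. (One computes on the divided power envelope of $\sX$ in projective space, with the standard lift of Frobenius. \'Etale covers lift uniquely to this envelope.)

\medskip
\paragraph{\textbf{Duality.}} In characteristic $p$ the $p$-th powers of functions are central in $\cD$. So for a perfect complex $\cQ$ of $\cD$-modules, $\Fr_*\DR(\cQ)$ is a coherent complex of $\cO$-modules. Its Grothendieck dual is $\Fr_*\DR(\DD\cQ)$. Indeed, evaluation followed by the Cartier operator gives a pairing, and for $\cQ=\cD$ this is the perfect pairing between $\Fr_*\cO$ and $\Fr_*\omega$.

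\medskip
\paragraph{\textbf{Sheaves of polynomial size.}} A coherent sheaf on the reduction of one of our fixed varieties has \emph{polynomial size} if it has a graded presentation whose size and degrees are at most $p^C$. By the degree bound used in Lemma \ref{lem_control}, it has regularity at most $p^C$. Every morphism between two such sheaves is therefore given by a matrix with size and degrees at most $p^C$. Heights play no role here.

So the property is stable under kernels and cokernels of arbitrary morphisms, under extensions and $\cE xt$, and under derived direct and inverse images by morphisms whose graph has degree at most $p^C$. A sheaf of polynomial size is locally free outside a hypersurface of degree at most $p^C$, given by a minor of its presentation.

\subsection{Proof of Proposition \ref{prop_frob}}
Put $\sX=X\times X$, $\sA=A'\times A'$ and $\sB=B'\times B'$. We work over $\overline{\F}_p$. All these varieties are defined over $\F_p$, and $\Fr$ is their $\overline{\F}_p$-linear Frobenius. Let $V$ be the Verschiebung $L\mapsto\Fr^*L$ of the dual abelian varieties. The Fourier--Mukai transform $\Phi$ from $\sA$ to $\sB$ satisfies $\Phi\circ\Fr_*=V^*\circ\Phi$ \cite{Mu}.

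For $r\ge0$ let $\cN_r=M'_r\oplus M''_r\oplus\cN'_r$ be the reduction of the complex of Proposition \ref{prop_int} attached to $V^rx_0\in B[m]$. Put
$$\cK_r=\Fr_*\DR(\cN_r),\qquad \cK'_r=\Fr_*\DR(M'_r),\qquad \sL_r=L_{V^rx_0}\boxtimes L_{-V^rx_0}.$$
The fiber of $\Phi(\cK_r)$ at $z\in\sB$ is $R\Gamma_{\dR}(\sX,\sL_r\otimes L_{Vz})[2n]$, where $L_{Vz}=\Fr^*L_z$ has its canonical connection. Let $\cH_r$ and $\cF_r$ be the quotients of $\cH^0\Phi(\cK_r)$ and $\cH^0\Phi(F^n\cK_r)$ by their torsion subsheaves. They have rank at most $d^2$.

\medskip
\emph{Step 1: $\cF_r$ is a saturated subsheaf of $\cH_r$.} Say that a perfect complex on $\sB$ has property (T) if, for each $k\ge1$, its fibers have cohomology in degree $-k$ only on a set of codimension greater than $k$. By the acyclicity lemma, such a complex has no cohomology sheaves in negative degrees and its $\cH^0$ is torsion-free. Property (T) is stable under extensions and under $V^*$.

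In characteristic zero the complexes $\Phi(\Gr^a_F\DR(M'\oplus M''))$ have property (T), by Lemma \ref{lem_codim} and the Hodge decomposition for unitary local systems. Likewise $\cH^0\Phi(\Gr^a_F\DR(\cN'))$ is a torsion sheaf. Every point of the special fiber lifts to a point with the same Hodge numbers. By semicontinuity, the two points have the same Hodge numbers for each direct summand of $\cN$. Both statements therefore hold modulo $p$.

Since $\Phi(\Gr^a_F\cK_r)=V^*\Phi(\Gr_F^a\DR(\cN_r))$, the summand $\cN'_r$ contributes only torsion to $\cH^0$. For $M'_r\oplus M''_r$, the transforms of $\Fr_*\DR$, of its step $F^n$ and of the quotient all have property (T). This proves the claim. It also shows that $\Phi(F^n\cK'_r)$ lies in degrees $\ge0$, and that $\cF'_r:=\cH^0\Phi(F^n\cK'_r)$ is a direct summand of $\cF_r$.

\medskip
\emph{Step 2: iteration of Frobenius.} Tensoring $\gamma$ with $\sL_r$ gives a morphism $F^n\cK_r\to\Fr_*\cK_{r+1}$. Applying $\Phi$ and dividing by torsion, we get
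$$\psi:\cF_r\to V^*\cH_{r+1}.$$
Let $\cL_r\subset\cH_0$ be the subsheaf of sections $s$ such that, successively, $\psi^js\in V^{j*}\cF_j$ for $j=0,\dots,r$. By Step 1 and the flatness of $V$, the $\cL_r$ form a decreasing sequence of saturated subsheaves.

The complexes $\Phi(\Gr_F^a\cK_j)$ are pullbacks of fixed complexes on $B\times B$ under maps of polynomial degree, since $Y\le p$. So $\cL_r$ has polynomial size, with an exponent that depends only on $r$ and the fixed data.

\medskip
\emph{Step 3: for each $r$ there is $r'>r$, depending only on $r$ and the fixed data, such that $\Hom(\cL_r,V^{r'*}\cF'_{r'})=0$.} Let $H$ be a power of the fixed ample bundle on $\sB$ such that $\cL_r\otimes H$ is globally generated. We can choose the exponent prime to $p$ and bounded by a power of $p$ depending on $r$. It is enough to show that $V^{r'*}\cF'_{r'}\otimes H$ has no sections. Let $\widehat H$ be the Fourier--Mukai transform of $H$, a vector bundle on $\sA$. By Step 1 and the projection formula,
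$$H^0(\sB,V^{r'*}\cF'_{r'}\otimes H)=\mathbb H^0(\sA,F^n\cK'_{r'}\otimes\Fr^{r'*}\widehat H).$$
By Serre duality this is dual to $\mathbb H^0(\sA,\cG\otimes\Fr^{r'*}\widehat H^\vee)$, where $\cG=\Fr_*\DR(\DD(M_{r'}'^{\,\ge n}))$. By Proposition \ref{prop_int}, $\cG$ has cohomology only in negative degrees. So it suffices to prove
\begin{equation}\label{eq_serre}
H^j(\sA,\cH^{-j}(\cG)\otimes\Fr^{r'*}\widehat H^\vee)=0\qquad\text{for } j>0.
\end{equation}
The complex $\cG$ is a summand of the dual of $F^n\cK_{r'}$, which is an extension of Frobenius direct images of the complexes $R(g\times g)_*(\Omega^a_{\sX}\otimes\sL_{r'})$, suitably shifted. Hence $\cH^{-j}(\cG)$ has polynomial size, with an exponent independent of $r'$.

The isogeny $\phi:\sB\to\sA$ defined by $H$ has degree prime to $p$, and $\phi^*\widehat H^\vee$ is a sum of copies of $H$ \cite[3.11]{Mu}. So the group in \eqref{eq_serre} embeds in a sum of copies of $H^j(\sB,\phi^*\cH^{-j}(\cG)\otimes H^{p^{r'}})$. The regularity of $\phi^*\cH^{-j}(\cG)$ is bounded by a power of $p$ depending only on $r$. Thus \eqref{eq_serre} holds when $r'$ is large in terms of $r$.

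\medskip
\emph{Step 4: the exceptional hypersurface.} Consider the sequence $0,0',0'',\dots$ given by Step 3. The rank of $\cL_r$ can drop at most $d^2$ times, so $\cL_r=\cL_{r'}$ for some term $r$ with $k:=r'\le C$. By Step 3 the composition
\begin{equation}\label{eq_zero}
\cL_k\xrightarrow{\ \psi^k\ }V^{k*}\cF_k\to V^{k*}\cF'_k
\end{equation}
is zero. Choose a hypersurface $Z\subset\sB$ of degree at most $p^C$ outside which the following sheaves are locally free for all $j\le k$: the cohomology sheaves of $V^{j*}\Phi$ applied to $\cK_j$, $F^n\cK_j$ and $\cK_j/F^n\cK_j$, and the cokernel of $\cL_{j-1}\to V^{j*}(\cH_j/\cF_j)$. All our constructions then commute with passage to the fiber at a point $z\notin Z$.

\medskip
\emph{Step 5: absolute Hodge classes.} On torsion points of order prime to $p$, the map $V$ is multiplication by $p$ composed with an element of $\mathrm{Gal}(\overline K/K)$. Regularity, the vanishing part and the span of the absolute Hodge classes are compatible with the rational structure of Betti cohomology, and with the Galois action on de Rham cohomology. Hence $V^k\Sigma(x_0)=\Sigma(V^kx_0)$.

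Let $y_1,y_2\in\Sigma(x_0)$ and write $(y_1,-y_2)=Vz$, with $z$ of order prime to $p$. Assume that $z\notin Z$. We claim that the space $H'(V^ky_1,V^ky_2)$ attached to $V^kx_0$ contains no nonzero absolute Hodge class.

Let $N$ be prime to $p$ and kill $x_0,y_1,y_2$, and put $D=H^{2n}_{\dR}(X_N\times X_N/\Z_p)$. Let $T$ be the span of the absolute Hodge classes in the geometric \'etale cohomology $H^{2n}(X_N\times X_N,\Q_p(n))$. The Galois group acts on $T$ through a finite quotient \cite[I, 2.9]{DMOS}. By the crystalline comparison theorem (\cite{FM}, \cite{Fa}), $T$ is unramified at $p$, and $D_{\mathrm{cris}}(T)$ is a subspace of $F^nD[1/p]$ on which $\varphi_n$ acts with finite order. So $\Lambda=D\cap D_{\mathrm{cris}}(T)$ is a direct summand of $D$, contained in $F^nD$, on which $\varphi_n$ is bijective.

The module $\Lambda\otimes W$ is stable under the deck group. Let $\Lambda_j$ be its component in $H^{2n}_{\dR}(\sX_W,\sL_j\otimes L_{V^{j+1}z})$. Then $\varphi_n$ maps $\Lambda_j$ isomorphically onto $\Lambda_{j+1}$, and its reduction is the fiber of $\psi$ at $V^jz$. Hence $\Lambda_0/p$ lies in the fiber of $\cL_k$ at $z$. By \eqref{eq_zero}, $\Lambda_k/p$ has zero projection to the summand given by $M'_k$. In particular this summand, over $W$, contains no primitive vector of $\Lambda_k$, so it meets $\Lambda_k$ in zero.

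The subspace $H'$ is defined by means of pullbacks, cup products and Gysin maps between smooth projective varieties over $\overline K$, as in the proofs of Lemmas \ref{lem_fib} and \ref{lem_pair}. It is therefore respected by the $p$-adic comparison isomorphism. This proves the claim.

By Lemma \ref{lem_pair}, every $(d+1)$-tuple of points of $\Sigma(x_0)$ has $(y_a,-y_b)\in V(Z)$ for some $a\neq b$. So $\Sigma(x_0)^{d+1}$ lies on a hypersurface of $(B')^{d+1}$ of multidegree $(\delta,\dots,\delta)$, with $\delta\le p^C$. If restriction to $\Sigma(x_0)$ were injective on sections of degree $\delta$, its $(d+1)$-st tensor power would be injective too. Hence $\Sigma(x_0)$ lies on a hypersurface of degree $\delta$. \hfill$\qed$

\section{Generic vanishing of absolute Hodge classes}\label{sec_main}

In this section we prove:

\begin{thm}\label{thm_main}
In the situation of Section \ref{sec_dec}, we have $H_{\van}(y)^G=0$ for all torsion points $y$ outside a thin set. Hence $\AH^i(X,L(y))\subset H_{\fib}(y)$ outside a thin set.
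\end{thm}

\subsection{Return to characteristic zero}
We keep the notation of Section \ref{sec_int}, and use two results on the torsion points of the fixed abelian variety $B'$. By a theorem of Serre \cite[Th\'eor\`eme 3]{Wi}, there is $c\ge1$ such that for each $u\in\widehat{\Z}^\times$ some element of $\mathrm{Gal}(\overline K/K)$ acts on all torsion points as $u^c$. By the quantitative Manin--Mumford theorem (\cite{GM}, after \cite{Hi}), the sum of the degrees of the maximal torsion cosets in a hypersurface of degree $\nu\ge2$ is at most $\nu^C$. The next lemma is a quantitative form of the non-archimedean equidistribution of torsion points \cite{CL}.

\begin{lem}\label{lem_lift}
Let $y\in B'$ be a torsion point of order prime to $p$. Assume that all its conjugates over $K$ reduce into a hypersurface of degree $\delta\ge2$. Then $\beta y=0$ for some nonzero $\beta\in\End(B')$ with $\|\beta\|\le\delta^C$.
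\end{lem}
\begin{proof}
Let $b=\dim B'$ and let $H$ be the fixed very ample bundle. The reduction of the orbit is stable under Frobenius, so we may choose the hypersurface over $\F_p$. Lift its equation to $s\in H^0(B'_{\Z_p},H^\delta)$.

For $e\ge1$, the graph of $[e]$ has degree $\Delta=(1+e^2)^b\deg B'$ in the Segre embedding. Put $t=2\Delta$ and $\nu=t(1+e^2)$. The monomials of bidegree $(t,t)$ restrict to sections of $H^\nu$ on the graph. Projecting the graph birationally onto a hypersurface, we see that at least
$$\tbinom{t+b+1}{b+1}-\tbinom{t+b+1-\Delta}{b+1}\ge\nu^b/C$$
of them are linearly independent.

Let $\tau=\kappa t$, where $\kappa$ is a constant to be chosen. The quotient of $H^0(B'_{\Z_p},H^\nu)$ by the multiples of $p^\tau$ and of $s^\tau$ has at most $p^{C\tau^2\delta\nu^{b-1}}$ elements. This is less than $p^{t\nu^b/C}$ if $e^2$ is a large constant times $\kappa^2\delta$. By the pigeonhole principle, some nontrivial combination $Q$ of our independent monomials, with integer coefficients of absolute value at most $p^t$, lies in $(p^\tau,s^\tau)$.

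The conjugates of $y$ are unramified at $p$. So $Q(y,ey)$, normalized by the coordinates, is divisible by $p^\tau$ at every place of $K(y)$ above our place of $K$. Torsion points have bounded height. If $Q(y,ey)\ne0$, the product formula therefore gives
$$\frac{\tau\log p}{[K:\Q]}\le t\log p+Ct,$$
which is false for $\kappa$ large. Thus $y$ lies on a hypersurface defined over $K$ of degree at most $\delta^C$.

Let $y+B''$ be a maximal torsion coset in this hypersurface. Its degree and the number of its conjugates are at most $\delta^C$. If $l$ is the order of $y$ in $B'/B''$, Serre's theorem gives at least $l^{1/2}/C$ conjugates. So $l\le\delta^C$. The orthogonal projector with kernel $B''$ in $\End(B')\otimes\Q$ has bounded norm and denominator at most $(\deg B'')^C$. We take for $\beta$ the product of this projector, its denominator and $l$.
\end{proof}

\begin{prop}\label{prop_coset}
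Let $x_0\in B[m]$ and let $y\in B'$ be a regular torsion point of order at most $\exp(Y)$. If $H_{\van}(y)^G\ne0$, then $\beta y=0$ for some nonzero $\beta\in\End(B')$ with $\|\beta\|\le Y^C$.
\end{prop}
\begin{proof}
The order of $y$ has at most $2Y$ prime factors. By the prime number theorem for the fixed field $K$, there is a prime $p$ with $Y\le p\le Y^C$ which does not divide it and for which Proposition \ref{prop_frob} holds. The conjugates of $y$ lie in the union of the sets $\Sigma(x_0')$, $x_0'\in B[m]$. This union reduces into a hypersurface of degree at most $Y^C$, and we apply Lemma \ref{lem_lift}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
Passing to the cover defined by $L_0$, we may assume that $L_0$ is trivial. We rename the morphism $f:X\to A$ and write $x$ for points of $B$.

We first reduce to a number field. Spread $f$ out over a smooth connected $\overline\Q$-variety $S$, so that $f$ is a geometric generic fiber. Shrink $S$ so that the strata of a stratification adapted to $R^{2i}f_*\C$ are topologically locally trivial over $S$. Then parallel transport preserves the spaces $H_{\van}(x)$. An absolute Hodge class on the generic fiber has finite monodromy, and it remains absolute Hodge on every fiber by \cite[I, 2.12]{DMOS}. By \cite{Ma} there is $s\in S(\overline\Q)$ with $\End(A_s)=\End(A)$. Thin sets of torsion points for $A_s$ and for $A$ then correspond, so it suffices to treat $f_s$.

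We will use the following consequence of Cramer's rule. There is a finite list of abelian varieties $B'$, namely the products of simple isogeny factors of $B$, with this property. If $J\subset B$ is an intersection of kernels of endomorphisms of norm at most $Y$, then there are $B'$ in the list, homomorphisms $\iota:B'\to B$ and $\pi:B\to B'$, and positive integers $e,m$, all of size at most $Y^C$, such that
$$\iota(B')=J^0,\qquad \pi\iota=[e],\qquad mJ\subset J^0.$$
Indeed, $\iota$ and $\pi$ are found by solving integral linear systems in a bounded number of unknowns. The finiteness of $\ker\iota$ is the non-vanishing of a polynomial of bounded degree. The order of $J/J^0$ divides a minor of a matrix acting on $H_1(B,\Z)$. If $J=B$ we take $B'=B$, $\iota=\mathrm{id}$ and $m=1$. We enlarge $K$ so that Proposition \ref{prop_coset} applies to the whole list.

Write $a(x)=\dim\AH^i(X,L_x)$, and let $a_0=a(f,\C)$ be the integer of Lemma \ref{lem_fib}. Let $T_D$ be the union of the kernels of the nonzero endomorphisms of $B$ of norm at most $D$. It is thin, and for large $D$ it contains all points that are not regular. By Lemma \ref{lem_fib} it is enough to prove that, for large $D$, every torsion point $x\notin T_D$ has $a(x)=a_0$. Suppose not, and let $x$ be a counterexample of minimal order $N$. Then $N\ge D/C$, so $N$ is large.

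For $Y\ge2$ let $J(Y)$ be the intersection of the kernels of the endomorphisms of norm at most $Y$ which kill $x$. Let $C_1$ be a large constant. As $\dim J(Y)$ is non-increasing in $Y$, there is a $Y$ with
$$\log N\le Y\le(\log N)^{C_1^{\dim B}},\qquad \dim J(Y)=\dim J(Y^{C_1}).$$
Choose $B',\iota,\pi,e,m$ for $J(Y)$, and let $q$ be the dual of $\iota$. We have $B'\neq0$, since otherwise $N\le m\le Y^C$, which is false for large $N$. Write $x=x_0+\iota y$ with $x_0\in B[m]$. The point $y$ is killed by $Nme$, and it is regular for $(qf,L_{x_0})$ because $x$ is regular for $f$.

We claim that $H_{\van}(y)^G=0$ for the pair $(qf,L_{x_0})$. Otherwise Proposition \ref{prop_coset}, with $Y^C$ in place of $Y$, gives $\beta\ne0$ with $\beta y=0$. The endomorphism $m\iota\beta\pi$ kills $x$, does not kill $J(Y)^0$, and has norm at most $Y^C$. For $C_1$ larger than this last constant, this contradicts the choice of $Y$. By Lemma \ref{lem_fib} we conclude that
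\begin{equation}\label{eq_transfer}
a(x)=a(qf,L_{x_0})\le a(x_0+\iota y')\qquad\text{for all torsion points } y'\in B'.
\end{equation}
If $J(Y)=B$, this says that $a(x)=a_0$, which is false. So some nonzero endomorphism of norm at most $Y$ kills $x$, and hence $Y>D$.

There are thus at most $Y^C$ nonzero endomorphisms $\alpha$ of norm at most $D$. Choose a prime $l\le Y^{C}$ which is larger than their number, and so large that $\alpha\iota$ is nonzero on $B'[l]$ whenever $\alpha\iota\neq0$. Let $y'\in B'[l]$. If $\alpha\iota=0$, then $\alpha(x_0+\iota y')=\alpha x\ne0$. If $\alpha\iota\ne0$, then $\alpha(x_0+\iota y')=0$ for at most a proportion $1/l$ of the points $y'$. Hence some $x'=x_0+\iota y'$ lies outside $T_D$. By \eqref{eq_transfer} we have $a(x')>a_0$. But the order of $x'$ is at most $ml\le Y^C<N$. This contradicts the minimality of $N$. \hfill$\qed$

\section{Jump loci and applications}\label{sec_loci}

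\subsection{Smooth varieties}

\begin{thm}\label{thm_smooth}
Let $X$ be a smooth complex projective variety and $i,k\ge0$. The torsion local systems $L$ with $\dim\AH^i(X,L)\ge k$ are the torsion points of a finite union of torsion cosets.
\end{thm}
\begin{proof}
We prove the statement for the intersection with each torsion coset, by induction on its dimension. The components of $\MB(X,1)$ are torsion cosets, so this suffices. A torsion coset has the form $L_0\otimes g^*\MB(A,1)$, where $A$ is a quotient of the Albanese variety. If $a(g,L_0)\ge k$, all its torsion points belong to the locus, by Lemma \ref{lem_fib}(2). Otherwise, by Theorem \ref{thm_main}, the locus meets it inside finitely many torsion cosets of smaller dimension.
\end{proof}

\begin{cor}\label{cor_periodic}
Let $X(N)\to X$ be the cover with group $H_1(X,\Z/N)$. The dimension of the space of absolute Hodge classes of codimension $i$ on $X(N)$ is a polynomial in $N$ whose coefficients are periodic functions of $N$.
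\end{cor}
\begin{proof}
This dimension is $\sum_{L^N=1}\dim\AH^i(X,L)$. By Theorem \ref{thm_smooth}, the summand is an integral combination of characteristic functions of torsion cosets. A torsion coset of dimension $r$ contains $N^r$ points of order dividing $N$ if $N$ is a multiple of a certain integer, and none otherwise.
\end{proof}

\begin{rem}
Andr\'e's motivated classes are absolute Hodge, and they also define a semisimple category of motives. Theorem \ref{thm_smooth} and Corollary \ref{cor_periodic} therefore hold for them, with the same deduction from Theorem \ref{thm_main}.
\end{rem}

\subsection{Projective varieties with $W_0H^1=0$}
Let $X$ be a projective variety and $X_\bullet\to X$ a simplicial resolution by smooth projective schemes. For torsion $L$, the space $\Gr^W_{2i}H^j(X,L)$ is the cohomology in degree $j-2i$ of the complex $H^{2i}(X_\bullet,L)$ \cite{D74}. It inherits an action of $G$, and its absolute Hodge classes are by definition the invariants.

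\begin{thm}\label{thm_sing}
Assume that $W_0H^1(X,\Q)=0$. The torsion local systems $L$ such that $\Gr^W_{2i}H^j(X,L)$ contains $k$ independent absolute Hodge classes are the torsion points of a finite Boolean combination of torsion cosets.
\end{thm}
\begin{proof}
By induction on the dimension, it suffices to show that on each torsion coset the number of such classes is constant outside finitely many smaller torsion cosets. Consider the translate by $L_0$ of the subtorus attached to a sub-Hodge structure $H\subset H^1(X,\Q)$.

By the hypothesis, $H^1(X,\Q)$ is the kernel of $H^1(X_0,\Q)\to H^1(X_1,\Q)$. So $H$ comes from a morphism $g_0:X_0\to A$ to an abelian variety with $H^1(A,\Q)=H$, and the two pullbacks of $g_0$ to $X_1$ differ by a locally constant map. This difference is a $1$-cocycle on the simplicial set $\pi_0(X_\bullet)$ with values in $A$. Its class is torsion, because $H^1(\pi_0(X_\bullet),\Q)=W_0H^1(X,\Q)=0$. After multiplying $g_0$ by an integer and translating it on each component, we get compatible morphisms $g_r:X_r\to A$. They descend to a continuous map $X\to A$, and the torsion points of our coset are the $L(y)$ with $y$ torsion.

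Choose a finite set $\Gamma\subset A$ as in the proof of Lemma \ref{lem_fib}, for all components of the three relevant $X_r$ at once. By Theorem \ref{thm_main}, for $y$ outside a thin set, restriction to $g_r^{-1}(\Gamma)$ identifies $\AH^i(X_r,L(y))$ with the subspace $P_\Gamma^G$ of $H^{2i}(g_r^{-1}(\Gamma),L_0)$. These identifications commute with the face maps, and the target does not depend on $y$. Taking $G$-invariants is exact, so the dimension of $(\Gr^W_{2i}H^j(X,L(y)))^G$ is constant for these $y$.
\end{proof}

\subsection{Prym varieties}
Here $C$ denotes a curve. We identify a Hodge group by its fourth moment, an idea due to Larsen.

\begin{thm}\label{thm_prym}
Let $C$ be a smooth complex projective curve of genus $g\ge3$, and let $L$ be a torsion local system of rank one outside a suitable thin set.

(1) The complexified Hodge group of $P_L$ acts on $H^1(C,L)$ through $\mathrm{SL}_{2g-2}$ if $C$ is not hyperelliptic, and through $\mathrm{Sp}_{2g-2}$ if it is. In both cases it maps onto this group.

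(2) The Hodge conjecture holds for all powers of $P_L$.
\end{thm}
\begin{proof}
(1) Consider the map $f:C^4\to \mathrm{Jac}(C)$ given by $x_1+x_2-x_3-x_4$. The image of $\mathrm{Sym}^2C$ in the Jacobian has trivial stabilizer, because the theta divisor does. It follows that the fibers of $f$ over nonzero points have dimension at most $1$. The fiber over $0$ is a surface with two components, or three if $C$ is hyperelliptic.

Put $H=H^1(C,L)$. For nontrivial $L$ we have $H^4(C^4,f^*L)=\End(H\otimes H^\vee)$. Hodge classes on abelian varieties are absolute \cite[I, 2.11]{DMOS}. By Theorem \ref{thm_main}, outside a thin set the commutant of the Hodge group in $\End(H\otimes H^\vee)$ has dimension at most $2$, respectively $3$.

By Schoen's theorem \cite{Sc}, the lines $\det H^1(C,L^a)\subset H^{2g-2}(P_L,\C)$ lie in the span of algebraic classes. So the Hodge group acts on $H$ with determinant $1$. If $C$ is not hyperelliptic, the bound shows that $\mathfrak{sl}(H)$ is an irreducible representation of this connected group. The Lie algebra of the image is a nonzero subrepresentation, so it is all of $\mathfrak{sl}(H)$.

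If $C$ is hyperelliptic, the hyperelliptic involution lifts to an involution $\sigma$ of the cyclic cover, which exchanges $L$ and $L^{-1}$. Then $(u,v)\mapsto\int u\cup\sigma^*v$ is an invariant symplectic form on $H$. The bound shows that the three resulting summands of $H\otimes H^\vee$ are irreducible. One of them is $\mathfrak{sp}(H)$, and we conclude as before.

(2) Enlarge the thin set to a finite union of algebraic subgroups, so that (1) holds for all $L^a$ with $a$ prime to the order of $L$. By Goursat's lemma, the Lie algebra of the Hodge group is a product of copies of $\mathfrak{sl}_{2g-2}$, respectively $\mathfrak{sp}_{2g-2}$. Each $H^1(C,L^a)$ is the standard representation of one factor, or its dual.

By the first fundamental theorem of invariant theory, the invariants in the tensor powers of $H^1(P_L,\C)$ are generated by invariants of degree $2$ and by determinants. The former are algebraic by the Lefschetz $(1,1)$ theorem. The latter are images of the classes $\det H^1(C,L^a)$ under elements of $\End(P_L)\otimes\C$ acting on the tensor factors, so they are algebraic by Schoen's theorem. Every Hodge class on a power of $P_L$ is a combination of pullbacks of such tensors.
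\end{proof}

\end{document}
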